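# The 4/3 law for capacity-achieving inputs: exact support asymptotics for the binomial and Poisson channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the capacity-achieving input of the binomial channel with $n$ trials has $(0.7308\ldots+o(1))\,n^{2/3}$ atoms. The best previous bounds were of orders $\sqrt{n\log\log n}$ and $n$. More generally, if the input is confined to any interval of Fisher length $L$, the number of atoms is asymptotic to $\frac38(3/4\pi^2)^{1/3}L^{4/3}$, uniformly in $n$ and in the interval. We also determine the asymptotic spacings and weights. The same law, with the same constant, follows for the peak-constrained Poisson channel with any dark current and for the Gaussian channel.

## 1. Introduction

Under a peak constraint, the optimal inputs of the Gaussian, Poisson and binomial channels have finite support. Liu, Xu and Xu [1] certify the first amplitudes at which the Gaussian support grows. The underlying question is how the number $K$ of atoms grows in general.

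Mattingly, Transtrum, Abbott and Machta [2] observed numerically, for both coin tossing and Gaussian noise, that capacity behaves like $\frac34\log K$. Abbott and Machta [3] argued heuristically for a universal law $K\propto L^{4/3}$, where $L$ is the Fisher length of the input set. The best rigorous results known to us are the following.

- **Binomial channel.** $c\sqrt{n\log\log n}\le K\le n/2+O(1)$, by Favano, Baniasadi, Zieder, Barletta and Dytso [4].
- **Poisson channel with peak $A$.** Barletta, Dytso and Shamai [5] proved $K=O(A)$ without dark current. The recent preprint [6] proves $K=\Omega(A^{2/3})$ for fixed dark current, and also treats Sibson information.
- **Gaussian channel with amplitude $A$.** Firdaus, Barletta and Dytso [7] proved $K=\Omega(A^{4/3})$. The high-amplitude counting law is the subject of the recent preprints [8, 9]. We claim no priority for the Gaussian case.

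We use no result from [1–9].

Write the binomial channel in its Fisher coordinate $x\in[0,\pi\sqrt n]$:
$$W(j|x)=\binom nj p^jq^{n-j},\qquad p=p(x)=\sin^2\frac{x}{2\sqrt n},\qquad q=1-p .$$
Restrict the input to a closed interval $J$ of length $L$, and put
$$c_*=\frac38\Big(\frac3{4\pi^2}\Big)^{1/3}=0.1588\ldots,\qquad k_*(x)=\Big(\frac{3\pi}2\operatorname{dist}(x,\partial J)\Big)^{1/3}.$$

**Theorem 1.** *Let $P$ be a capacity-achieving input on $J$, with $K$ atoms. As $L\to\infty$, uniformly in $n$ and $J$,*
$$K=(c_*+o(1))L^{4/3}.$$
*All but $o(K)$ of the atoms $x$ lie at distance $(1+o(1))\,2\pi/k_*(x)$ from the next atom and have probability $(1+o(1))\,2\pi/(Lk_*(x))$.*

**Corollary 2.**

1. *For the unconstrained binomial channel, $K\sim\frac38(3\pi^2/4)^{1/3}n^{2/3}$.*
2. *For the Poisson channel with mean in $[\lambda_0,\lambda_0+A]$, $K\sim 2^{4/3}c_*(\sqrt{A+\lambda_0}-\sqrt{\lambda_0})^{4/3}$ whenever the right side tends to infinity. For fixed $\lambda_0$, $K\sim0.4002\ldots A^{2/3}$.*
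3. *For the unit-variance Gaussian channel on $[-A,A]$, $K\sim2^{4/3}c_*A^{4/3}$.*

**Method.** We measure the deviation of $P$ from an explicit smooth measure. Where this deviation has size $e^{-k^2}$, the atoms turn out to be $2\pi/k$ apart. A Liouville argument shows that the slope of $k^3$ is an odd multiple of $3\pi/2$ (Section 3). Counting signs in Pascal's triangle shows that the multiple is $\pm1$ (Section 4). Section 5 supplies the boundary condition, and Section 6 integrates. We touch $k^3$ by test functions from one side only, an idea of Barron and Jensen [10].

## 2. An exact reformulation

Throughout, $L$ (hence $n$) is large, $c,C$ are positive constants, $z=x+iy$, and $f^*(z)=\overline{f(\bar z)}$. We call $0$ and $\pi\sqrt n$ the *walls*. Let $d=d(x)$ be the distance to the walls, so that $npq\asymp d^2$. Define $\xi_j$ by $p(\xi_j)=j/n$, and write $Wf(z)=\sum_jW(j|z)f_j$.

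Let $\mathcal D_\xi(\zeta)=D(W(\cdot|\xi)\,\|\,W(\cdot|\xi+\zeta))$. The Bhattacharyya and $\chi^2$ bounds for one toss give, for real $\zeta$,
$$\zeta^2/4\le\mathcal D_\xi(\zeta)\le\zeta^2\big(1+C|\zeta|/d(\xi+\zeta)\big)^2. \tag{1}$$
For complex $|\zeta|\le cd(\xi)$, Cauchy's estimates give
$$\mathcal D_\xi(\zeta)=\zeta^2/2+\gamma(\xi)\zeta^3+O(|\zeta|^4/d^2), \tag{2}$$
with $\gamma$ real, $\gamma=O(1/d)$ and $\gamma'=O(1/d^2)$.

For $|y|\le cd$, the arguments of $p(z)$ and $q(z)$ are small, and $|p|+|q|=\cosh(y/\sqrt n)$. Hence, for $t,t'\in[0,\infty]$,
$$|pe^{-t}+qe^{-t'}|^n\le e^{-cd^2\min(1,t+t')},\qquad |W(j|z)|\le e^{y^2/2}W(j|x^\circ), \tag{3}$$
where $p(x^\circ)=|p|/(|p|+|q|)$ and $x^\circ=x+O(y^2/d)$.

### The reference measure

Let $\psi$ be the digamma function. In the spirit of Cheraghchi's digamma distribution [11], set
$$\mathsf m(z)=\sqrt{2\pi}\,e^{z\psi(z+1)-z-1/2},\qquad \mathsf s(z)=\frac{\mathsf m(z)}{\Gamma(z+\frac12)},\qquad Q_j=\sqrt n\,\frac{\mathsf m(j)\mathsf m(n-j)}{j!\,(n-j)!}.$$
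On $\operatorname{Re}z\ge-\frac14$, the functions $\mathsf s^{\pm1}$ are holomorphic and equal $1\mp\frac1{24(z+1)}+O((1+|z|)^{-2})$. Laplace inversion therefore gives
$$\mathsf s(z)^{\pm1}=\int_{[0,\infty)}e^{-tz}\eta_\pm(dt)\quad(\operatorname{Re}z\ge0),\qquad \eta_\pm=\delta_0+O(e^{-t/4})\,dt. \tag{4}$$
Since $W(j|x)=W(j|\xi_j)e^{-\mathcal D_{\xi_j}(x-\xi_j)}$, Stirling's formula and (1) give
$$Q_j\asymp W(j|\xi_j),\qquad W(j|x)\le CQ_je^{-(x-\xi_j)^2/4},\qquad\sum_{\xi_j\in[x,x+1]}Q_j\le C. \tag{5}$$

**Lemma 3.** *There is a positive measure $\mu^0=\rho\,dx$ with $\int W(j|x)\,d\mu^0=Q_j$ for all $j$. Its density is real-analytic between the walls, and $\rho(z)=1+O(d^{-2})$ for large $d$ and $|y|\le cd$.*

*Proof.* We have $z\psi(z+1)=z\psi(1)+\sum_{i\ge1}(\frac zi-1+\frac i{i+z})$. The $i$th summand is $\log\mathbb E e^{z(1-Z_i)/i}$, where $Z_i$ is compound Poisson with rate one and standard exponential jumps. For independent $Z_i$, the series $\sum(1-Z_i)/i$ converges. So $\mathsf m$ is the Mellin transform of a positive measure $\mathsf M$. By (4) and uniqueness of Mellin transforms, $\mathsf M$ has density $\lambda^{-1/2}\int e^{t/2-\lambda e^t}\eta_+(dt)$.

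Let $\mu^0$ be the image of $\frac{\sqrt n}{n!}(\lambda+\lambda')^n\,\mathsf M\otimes\mathsf M$ under $p=\lambda/(\lambda+\lambda')$. Its output is $Q$, and
$$\rho=\iint e^{(t+t')/2}(pe^t+qe^{t'})^{-n-1}\eta_+(dt)\eta_+(dt').$$
The estimate follows from $|pe^t+qe^{t'}|\ge e^{t\operatorname{Re}p+t'\operatorname{Re}q}$. ∎

### The optimality conditions

For $Y\sim\mathrm{Bin}(n-1,p)$ one has $\mathbb E\psi(Y+1)=\psi(n)-\sum_{i<n}q^i/i$. Substitution gives
$$\sum_jW(j|x)\log\frac{W(j|x)}{Q_j}=c_n-R(x),\qquad R=\sum_{i\ge n}\Big(\frac ni-1\Big)(pq^i+qp^i)\le0,$$
where $c_n\to-\frac12\log(2\pi e)$. We extend $R$ to the walls by continuity. The first half of $R$ equals $q^n\big(np\int_0^1\frac{t^{n-1}dt}{1-tq}-1\big)$, so (3) gives $|R(z)|\le Ce^{-cd^2}$ for $|y|\le cd$.

Let $\mathrm{Cap}$ be the capacity, and define
$$\mu=e^{\mathrm{Cap}-c_n}P,\qquad\nu=\mu-\mu^0,\qquad u_j=\frac1{Q_j}\int W(j|x)\,d\nu,\qquad g_j=\log(1+u_j).$$
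The Karush–Kuhn–Tucker conditions for $v(x)=\mathrm{Cap}-D(W(\cdot|x)\|PW)$ read
$$v=Wg+R,\qquad v\ge0\text{ on }J,\qquad v=0\text{ on }\operatorname{supp}\mu. \tag{6}$$
Since $pq\,\partial_p^2v$ is a nonzero polynomial in $p$, the support is finite.

Add to $\nu$ its mirror image in $0$, and extend the sum with period $2\pi\sqrt n$. Put $\mathsf c(z)=\cos(z/2\sqrt n)$. Our main unknown is
$$w(z):=\sum_jW(j|z)\,\mathsf s(j)\mathsf s(n-j)u_j=b_n\int_{\rm period}\mathsf c(z-x')^{2n}\,d\nu(x'). \tag{7}$$
The second equality follows from the duplication formula and the binomial theorem. The constant $b_n=4^n/(2\pi\sqrt n\binom{2n}n)\to(4\pi)^{-1/2}$ gives the kernel integral one. Write
$$\omega_h(x)=\max_{|y|\le h}|w(x+iy)|.$$

**Lemma 4.** *The following hold uniformly in $n$ and $J$.*

*(a) Unit intervals have bounded $\mu$- and $\mu^0$-mass. Hence $|u_j|\le C$, and $|w(z)|\le Ce^{y^2/4}$ for $|y|\le\sqrt n$.*

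*(b) $|g_j|\le C(1+\operatorname{dist}(\xi_j,J))^4$.*

*(c) $\omega_1(x)\to0$ as $\operatorname{dist}(x,\partial J)\to\infty$ with $x\in J$.*

*Proof.* (a) In a unit interval $I$ with $\mu(I)>0$, take the atom $x$ nearest to a wall. By convexity of divergence and (1),
$$0=v(x)=c_n-D(W(\cdot|x)\|\mu W)\ge\log\mu(I)-C.$$
For $\mu^0$, use Lemma 3 away from the walls and $Q_0=Q_n=O(1)$ near them. The consequences follow from (5) and from $|\mathsf c(z)|^{2n}\le e^{y^2/4-cx^2}$, valid for $|x|\le\pi\sqrt n$ and $|y|\le\sqrt n$.

(b) On $J$ we have $Wg\ge0$. Jensen's inequality and (5) give
$$1\le W(1+u)(x)\le C\int e^{-(x-x')^2/8}d\mu(x').$$
Hence $\mu[x-C,x+C]\ge c$ for $x\in J$. Apply this at the point of $J\cap\{d\ge C+1\}$ nearest to $\xi_j$, and use the upper bound in (1).

(c) Let $r^2=\operatorname{dist}(x_0,\partial J)$ and $\chi(x)=e^{-|x-x_0|/r}$. By (5), (6) and (b),
$$\sum_jQ_j\chi(\xi_j)g_j\big(u_j+O(1/r)\big)=\int\chi\,Wg\,d\nu=-\int\chi v\,d\mu^0-\int\chi R\,d\nu\le C/r.$$
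Also $g_j(u_j+O(1/r))\ge cu_j^2-C/r^2$. Thus $w(x_0)^2\le C\sum_jQ_j\chi(\xi_j)u_j^2\le C/r$. A normal-families argument extends the conclusion to $|y|\le1$. ∎

Integrating (7) over $J$ and using (c) gives
$$\mu(J)=(1+o(1))L. \tag{8}$$

**Lemma 5.** *Let $F_1,F_2$ be $w$ and $Wu$, in either order. For large $d$, $|y|\le cd$ and $0<r\le cd$,*
$$|F_1(z)-F_2(z)|\le\frac C{d^2}\sup_{|\tilde z-z|\le r,\ |\operatorname{Im}\tilde z|\le2|y|}e^{-cd|\tilde z-z|}|F_2(\tilde z)|+Ce^{y^2/2-crd}.$$

*Proof.* Multiplying $f_j$ by $e^{-tj-t'(n-j)}$ changes $Wf(z)$ to $(pe^{-t}+qe^{-t'})^nWf(\tilde z)$, where the odds $p/q$ at $\tilde z$ are $e^{t'-t}$ times those at $z$. For small $t+t'$, we have $|\tilde z-z|\le Cd(t+t')$ and $|\operatorname{Im}\tilde z|\le2|y|$. Integrate against $\eta_\pm\otimes\eta_\pm$. The atom at $(0,0)$ gives $F_2(z)$. Use the first bound in (3) when $t+t'\le cr/d$. Otherwise use the second bound, followed by the first at $x^\circ$. ∎

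## 3. Quantization of the slope

Consider a sequence of problems, each with a base point that we translate to $0$. Let $k\to\infty$. We use two types of comparison frequency $\kappa$, with $\kappa(0)=k$.

- **Type A:** $\kappa(z)^2=k^2+hz$, where $h\to\infty$ and $h/k\to0$.
- **Type B:** $\kappa(z)^3=k^3+\frac32\Lambda z$, where $\Lambda=O(k)$ is real. Here we set $h=1$.

Put $\ell=c_0k^2/h$, with $c_0\le1$ fixed so that $|\kappa-k|\le k/10$ on $|z|\le4\ell$. Define
$$\phi(z)=\int_0^z\kappa,\qquad E=e^{i\phi},\qquad S(z-2i\kappa(z))=i\phi(z)+\kappa(z)^2,\qquad V=e^S.$$
Thus $V$ is the saddle-point approximation to the smoothing of $E$ by the kernel $e^{-x^2/4}/\sqrt{4\pi}$. We have $S'(z-2i\kappa(z))=i\kappa(z)$ and $S''=O(h/k)$. Lagrange inversion gives, on $|z|\le2\ell$,
$$S=i\phi+i\sum_{r\ge1}\frac{(2i)^r}{(r+1)!}\,\partial^{r-1}(\kappa^{r+1}),$$
with $r$th term $O(k^2(Ch/k)^{r-1})$. Therefore
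$$S=i\phi-\mathcal E-i\mathcal P,\qquad\mathcal E=\kappa^2+O(h^2),\qquad\mathcal P=2\kappa^2\kappa'+O(h^3/k), \tag{9}$$
where $\mathcal E,\mathcal P$ are holomorphic and real on the real axis. In type A, $\mathcal P'\sim h^2/2k$ for $z=O(k)$. In type B, $\mathcal P=\Lambda+o(1)$, and $\mathcal E=\kappa^2+o(1)$ if $\Lambda$ is bounded.

Put $V_*(z)=|V(x-i\max(|y|,h))|$. For $|x|\le\ell$ and $|y|\le3k$, (9) gives
$$\log V_*(z)=-\kappa(x)^2+\kappa(x)\max(|y|,h)+O(h^2). \tag{10}$$

The *touching hypothesis* (T) is that $[-\ell,\ell]\subset J$, that $k^4/n\to0$, and that for a bounded sequence $\varepsilon\ge0$,
$$\omega_h(x)\le CV_*(x)e^{\varepsilon x^2/k^2}\quad(|x|\le\ell),\qquad\omega_h(0)\ge cV_*(0). \tag{T}$$

**Proposition 6.** *Assume (T).*

*(a) Type A is impossible.*

*(b) In type B, for fixed $s_1<s_2$, the interval $[s_1k,s_2k]$ contains $(s_2-s_1+o(1))k^2/2\pi$ atoms. For all but $o(k^2)$ of them, the $\mu$-mass and the gap to the next atom are $(1+o(1))2\pi/k$.*

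*(c) If moreover $\varepsilon\to0$, then $e^{i\Lambda}\to-1$.*

*(d) If moreover $\Lambda$ is bounded and $k^3=O(d(0))$, then $|\Lambda|\to\pi$.*

We prove (a)–(c) here and (d) in Section 4. We may pass to subsequences. Write $f\lesssim f'$ for $f\le Ce^{o(h^2)}f'$; in type B this is an ordinary constant bound. Estimates are uniform for $|x|\le Mk$, for any fixed $M$, and $\delta>0$ is small and fixed. In this range $d\ge ck^2/h\gg k$.

**Step 1: bounding $w$.** Consider the subharmonic function $\log|w/V|-\varepsilon\operatorname{Re}(z^2)/k^2$ on
$$\{|x|<\ell,\ -2\kappa(x)<y<-h\}.$$
It is at most $C$ on the top by (T). It is at most $C$ on the bottom, where $|V|=e^{y^2/4}$. On the sides it is at most $Ck^2$. Seen from $|x|\le Mk$, the sides have harmonic measure at most $Ce^{-ck/h}$, and $k^2e^{-ck/h}=o(h^2)$. Hence
$$|w(z)|\lesssim V_*(z)e^{\varepsilon x^2/k^2}\qquad(|y|\le2\kappa(x)), \tag{11}$$
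with a constant independent of $M$. In type B we may thus assume that
$$(w/V)(ks)\to F(s)\quad\text{locally uniformly on }-2<\operatorname{Im}s<0.$$
If $\varepsilon\to0$, then $F$ is bounded.

**Step 2: a Cauchy transform.** For nonreal $z$, set
$$\mathcal C_\zeta(z)=\frac1{2\pi i}\int_{\rm period}\Big(\frac{\mathsf c(\zeta-x')}{\mathsf c(\zeta-z)}\Big)^{2n+1}\frac{d\nu(x')}{2\sqrt n\,\sin\frac{x'-z}{2\sqrt n}}.$$
For $z,\zeta=O(k)$, differentiation and $k^4/n\to0$ give
$$\partial_\zeta\mathcal C_\zeta(z)=\frac{2n+1}{8\pi i\,nb_n}\frac{w(\zeta)}{\mathsf c(\zeta-z)^{2n+2}}=\frac{1+o(1)}{i\sqrt{4\pi}}\,w(\zeta)e^{(\zeta-z)^2/4}. \tag{12}$$
Fix a real centre $\zeta_0=O(k)$, and write $\mathcal C=\mathcal C_{\zeta_0}$ for $y>0$. Put
$$\Diamond=\{|x-\zeta_0|+|y|\le(2-\delta)k\},\qquad\Sigma(z)=1+\int_{|x'-z|\le1}\frac{d|\nu|(x')}{|x'-z|}.$$
Then $\Sigma\le C(1+1/|y|)$, and $\Sigma$ has bounded integrals over unit squares. We claim that
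$$|\mathcal C(z)|\lesssim|E(z)|\Sigma(z)\qquad(z\in\Diamond,\ y>0). \tag{13}$$

The function $\Psi(\zeta)=S(\zeta)+(\zeta-z)^2/4$ has a critical point at $\zeta_s=z-2i\kappa(z)$, with critical value $i\phi(z)$, and $\Psi''=\frac12+o(1)$. So $|e^{\Psi(\zeta)}|\le|E(z)|e^{-|\zeta-\zeta_s|^2/5}$ on the vertical line through $\zeta_s$. Let $\zeta_1$ be the point where this line meets the curve $y=-2\kappa(x)$. Integrate (12) from $\zeta_0$ horizontally to this line, then down to $\zeta_1$. There are three contributions.

- By (10) and (11), the part of the path with $|\operatorname{Im}\zeta|\le h$ contributes at most
$$|E(z)|\exp\big(\tfrac14[(x-\zeta_0)^2-(2k-y)^2]+o(k^2)\big)=o(|E(z)|).$$
- The rest of the path contributes $\lesssim|E(z)|$, by (11).
- Direct estimation gives $|\mathcal C_{\zeta_1}(z)|\le C|e^{\Psi(\zeta_1)}|\Sigma(z)$, because $|V(\zeta_1)|=e^{(\operatorname{Im}\zeta_1)^2/4}$.

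This proves (13). In type B with $y\ge\delta k$, the third term is also negligible. Laplace's method then gives
$$\mathcal C(z)/E(z)=F(z/k-2i)+o(1). \tag{14}$$

**Step 3: the nonlinear term.** Put
$$\mathcal U_t(\xi)=\int e^{-\mathcal D_\xi(x-\xi)/t}\,d\nu(x),$$
where the integral is over the original, unreflected measure. For $6/k^2\le t\le1$ and $|\xi-\zeta_0|\le1$,
$$\mathcal U_t(\xi)=2\operatorname{Re}\int_{-k/2}^{k/2}e^{-\mathcal D_\xi(s+itk)/t}\,\mathcal C(\xi+s+itk)\,ds+O\big(e^{-tk^2/2-k^2/(10t)}\big). \tag{15}$$
To see this, discard $|x-\xi|>3k/2$ using (1) and (2). The jump of $\mathcal C_{\zeta_0}$ across the real axis is $\nu$. Apply Cauchy's formula along the displayed segment, the segments joining its ends to $\xi\pm3k/2$, and their reflections. At a point $\xi+s+iy$ of a joining segment, $\log|e^{-\mathcal D/t}E|$ equals
$$-\frac{tk^2}2+\frac{(tk-y)^2-s^2+o(k^2)}{2t},$$
and $|s|\ge k/2+tk-y$. Averaging the real endpoints over unit intervals handles the factor $\Sigma$. This proves (15).

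Take $t=1$ and $\zeta_0=\xi=\xi_j$. By (2) and (13), the logarithm of the modulus of the integrand is at most
$$k^2/2-k\kappa(\xi_j)-s^2/2+O(h|s|+h^2).$$
Since $\kappa(\xi_j)-k=O(h)$, we obtain
$$|u_j|\le e^{-\kappa(\xi_j)^2/2+O(h^2)}\qquad(\xi_j=O(k)). \tag{16}$$
In this range $0\le u_j-g_j\le Cu_j^2$. Use (3) and (5), with Lemma 4(b) for the terms where $|\xi_j-x^\circ|>3k$. This gives $|W(u-g)(z)|\le e^{-\kappa(x)^2+y^2/2+O(h^2)}$. Comparison with (10) yields
$$|v-Wu|=o(V_*),\qquad|v|\lesssim V_*\qquad(|y|\le(2-\delta)k), \tag{17}$$
where the second bound uses (11) and Lemma 5 with $r=\delta k/2$. In type B the same argument gives $v-w=o(V_*)$.

**Step 4: a holomorphic envelope.** By the Plemelj formula, $\mathcal C$ continues meromorphically to $\Diamond$, with simple poles exactly at the atoms, and $\mathcal C+\rho=-\mathcal C^*$. Define
$$\Theta=\frac{\mathcal C}{\mathcal C+\rho},\qquad H=\frac{v\,\mathcal C\,\mathcal C^*}{\rho^2}.$$
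By (6), $v$ vanishes to at least second order at each of these atoms. **Hence $H$ is holomorphic.** Moreover,
$$\mathcal C=\frac{\rho\Theta}{1-\Theta},\qquad v=H\,(2-\Theta-\Theta^{-1}). \tag{18}$$
On the real axis, $\Theta=e^{i\theta}$ with $\theta$ real, and $0\le v\le4H$. The atoms are the solutions of $\theta\in2\pi\mathbb Z$. Comparing residues shows that their masses are $2\pi\rho/\theta'$.

Take $\zeta_0=0$ and $\Omega=\max_{|x|\le k}He^{\mathcal E}$. We claim that
$$\Omega\gtrsim1. \tag{19}$$
Suppose $\Omega\le1$, and consider $|v/V|$ on the rectangle $|x|\le k$, $-4h\le y\le0$. It is at most $4\Omega$ on the top, $\lesssim1$ on the bottom, and $\lesssim e^{Ckh}$ on the sides. Seen from $|x|\le k/2$, $-2h\le y\le0$, the top has harmonic measure at least $1/3$, and the sides at most $Ce^{-ck/h}$. So $|v|\lesssim\Omega^{1/3}V_*$ for $|x|\le k/2$, $|y|\le2h$. Now (17) and Lemma 5 give
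$$\omega_h(0)\le\big(Ce^{o(h^2)}\Omega^{1/3}+o(1)\big)V_*(0).$$
The lower bound in (T) implies (19).

In the other direction, (9), (13) and (17) give, for any centre and $z\in\Diamond$ with $y>0$,
$$\log|He^{\mathcal E}|\le-\operatorname{Im}\mathcal P+2\log\Sigma+Ckh\,\mathbf 1_{y\le h}+C+o(h^2). \tag{20}$$
The left side is subharmonic and symmetric about the real axis.

**Proof of (a).** Apply (20) on the boundary of $|x|\le3k/2$, $|y|\le\delta k$. On the horizontal sides, the bound is at most $-\delta h^2/3$. Seen from $[-k,k]$, harmonic measure has density at most $Ce^{-c/\delta}/k$ on the vertical sides. Therefore
$$\log\Omega\le(-\delta/4+Ce^{-c/\delta})h^2.$$
For small $\delta$ this contradicts (19). ∎

**Proof of (c).** In type B, the right side of (20) has bounded averages over discs of radius comparable to $k$. So the functions $(He^{\mathcal E})(ks)$ form a normal family. Suppose $e^{i\Lambda}\to\varpi$. By (9), (14) and $v-w=o(V_*)$, their limit in the upper half-plane is
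$$G(s)=-\varpi\,F^*(s)F(s-2i), \tag{21}$$
whatever the centre. Varying the centre shows that $G$ is holomorphic on $|\operatorname{Im}s|<2$ and nonnegative on $\mathbb R$. By (19), $G\not\equiv0$. So far we have used only that $\varepsilon$ is bounded.

If $\varepsilon\to0$, then $G$ is bounded. For real $s$, we have $G(s+i)=-\varpi|F(s-i)|^2$. Thus $G$ maps each of $\mathbb R$ and $\mathbb R+i$ into a line through $0$. Repeated Schwarz reflection extends $G$ to a bounded entire function. Hence $G$ is a positive constant, and $\varpi=-1$. ∎

**Proof of (b).** Work away from the zeros of $G(z/k)$. There $|H|\asymp|e^{-\mathcal E}|$, and (18) shows that $\Theta$ has no zeros or poles. By (13), (17) and (18), the harmonic function $\log|\Theta/E|$ is $O(1)$ for $|y|\ge1$ and $O(k)$ for $|y|\le1$. The mean value property on discs of radius comparable to $k$ makes it $O(1)$ throughout. Hence $\theta'=\kappa+O(1/k)\sim k$. This gives the count, masses and gaps away from the zeros of $G$.

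Since $F\not\equiv0$, the subharmonic functions $k^{-2}\log|v(ks)|$ converge almost everywhere to $-1+|\operatorname{Im}s|$. They are locally bounded above, so they converge in $L^1_{\rm loc}$. Taking Laplacians shows that an interval of length $\delta k$ contains at most $(\delta/\pi+o(1))k^2$ zeros of $v$. Small neighbourhoods of the zeros of $G$ are therefore negligible. ∎

When $\varepsilon\to0$ we need one more fact. The limit $F(s-2i)$ of $\Theta/E$ has modulus $1$ on $\mathbb R$ and $\sqrt G$ on $\mathbb R+i$. By (21) it is bounded above and below between these lines. Its log-modulus is therefore linear in $\operatorname{Im}s$. So, for real constants $b_0,b$,
$$\theta(z)=\phi(z)+b_0+bz/k+o(1)\qquad\text{on }\Diamond. \tag{22}$$

## 4. Sign counting: proof of Proposition 6(d)

By (c), we may assume that $\Lambda$ converges to $(2m+1)\pi$, and we now write $\Lambda$ for the limit. We show that $m\le0$. The reflection $p\leftrightarrow q$ then gives $m\ge-1$.

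Shift the origin by $O(1/k)$ so that it is an atom. By (9), (22) and the constancy of $G$, on $\Diamond$,
$$\theta(z)=kz+\frac{bz}k+\frac{\Lambda z^2}{4k^2}+o(1),\qquad H(z)=H(0)e^{-\Lambda z/k}(1+o(1)), \tag{23}$$
with $H(0)\asymp e^{-k^2}$. Put $a=\Lambda/4-\gamma(0)k^3$, which is bounded by hypothesis. For $N\ge n$ and $t=n/N$, define two lattice paths
$$j_N=\Big\lfloor Np\Big(\frac{at^2}k\Big)\Big\rfloor,\qquad j'_N=\Big\lfloor Np\Big(\frac{at^2+\Lambda(1-t)}k\Big)\Big\rfloor.$$
They start at the same point $j_n=j_n'$. Their increments lie in $\{0,1\}$, since the $N$-derivatives before rounding are $p+o(pq)$. Rounding changes the argument of $p$ by $O(t/d)$.

Let $\mathrm{run}(f;j)$ be the number of maximal blocks of positive entries in $f_0,\dots,f_j$. We use an elementary fact.

> (∗) Let $f'$ sample the piecewise linear interpolant of $f$ at increasing points. Suppose $f_j>0$, $f'_{j'}>0$, and $f'_{j'}$ is sampled within distance one of $j$. Then $\mathrm{run}(f';j')\le\mathrm{run}(f;j)$. This remains true if $f'_0$ is then decreased.

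Indeed, the interpolant is positive between $j$ and that sample point, and sampling cannot create positive blocks.

Let $K_0$ be the number of atoms at or to the left of $0$. We prove that
$$K_0+m\le\mathrm{run}(g;j_n)=\mathrm{run}(u;j_n)\le K_0, \tag{24}$$
which gives $m\le0$.

### The upper bound in (24)

Put $U_N(j)=\int p^jq^{N-j}d\nu$. It has the sign of $\mathcal U_t(\xi)$, where $p(\xi)=j/N$. We first show that $U_N(j_N)>0$ for all $N\ge n$.

If $tk^2\ge6$, then $|\Theta|\le e^{-5.9}$ on the segment in (15). Inserting (2), (18) and (23) gives, for $\xi=O(1/k)$,
$$\mathcal U_t(\xi)=2\sqrt{2\pi t}\,e^{-tk^2/2-bt}\big[\cos(k\xi-at^2)+e_t\big],\qquad|e_t|\le0.01.$$
This is positive along the path. If $tk^2\le6$, the atom at $0$ contributes $(1+o(1))2\pi/k$. The measure $\mu^0$ contributes only $(1+o(1))\sqrt{2\pi t}$, and $\sqrt{12\pi}<2\pi$. So positivity holds here too.

Since $U_N(j)=U_{N+1}(j)+U_{N+1}(j+1)$, (∗) gives $\mathrm{run}(u;j_n)\le\mathrm{run}(U_N;j_N)$.

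The kernel $p^jq^{N-j}$ is totally positive. So it does not increase the number of sign changes, and it preserves the first sign when that number is preserved [12, Ch. 5]. Consequently the whole row $U_N$ has at most $K$ positive blocks. (To handle zero entries and atoms at the walls, first enlarge $\mu^0$ slightly and move those atoms slightly inward.)

Now fix the problem and let $N\to\infty$. The entry $U_N(\lfloor Np(x)\rfloor)$ is eventually positive if $x$ is an atom, and eventually negative at any other point where $\rho>0$. So the $K-K_0$ atoms to the right of $0$ account for $K-K_0$ separate blocks beyond $j_N$. This proves the upper bound.

### The lower bound in (24)

In a sequence of independent tosses, let $S_N$ be the number of heads among the first $N$. Let $T$ be the length of the initial constant run. Put
$$A_N(j)=\mathbb E\Big[g_{S_n}+\Big(\frac n{\min(T,N)}-1\Big)\mathbf 1_{T\ge n}\ \Big|\ S_N=j\Big].$$
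Then $A_n=g$, $A_{N+1}(0)\le A_N(0)$, and
$$A_{N+1}(j)=\tfrac j{N+1}A_N(j-1)+\big(1-\tfrac j{N+1}\big)A_N(j)\qquad(1\le j\le N).$$
By the formula for $R$, $A_N(\lfloor Np(x)\rfloor)\to v(x)$ as $N\to\infty$.

We claim that, uniformly in $N\ge n$, for $j/N=p(\xi)$ and $\xi=O(1/k)$,
$$A_N(j)=2H(0)\Big[1-e^{tk^2/2+bt}\big(\cos(k\xi-at^2+\Lambda t)+o(1)\big)\Big]. \tag{25}$$
Granting this, $A_N(j_N')\ge H(0)>0$ for all $N$, because $\cos\Lambda=-1$. Fix the problem and apply (∗) to $A_N-\epsilon$, for a sufficiently small $\epsilon>0$. This gives $\mathrm{run}(A_N-\epsilon;j_N')\le\mathrm{run}(g;j_n)$.

As $N\to\infty$, the path tends to $x=(2m+1)\pi/k$, which lies in the $(K_0+m)$th gap between atoms. The function $v$ vanishes at every atom and is positive somewhere in every gap. So there are eventually at least $K_0+m$ positive blocks, as required.

It remains to prove (25). The term involving $T$ is at most $p^n+q^n$ in absolute value, which is negligible. Let $p=p(\xi)$ and $\sigma^2=npq$. For any sequence $f$,
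$$\mathbb E[f_{S_n}|S_N=j]=\frac{1}{2\pi\,\mathbb P_p(S_N=j)}\int_{-\pi}^\pi\mathbb E_p[f_{S_n}e^{i\vartheta S_n}]\,(q+pe^{i\vartheta})^{N-n}e^{-ij\vartheta}\,d\vartheta. \tag{26}$$
We first discard $\sigma|\vartheta|>1.9k$, with an error $o(e^{-k^2+tk^2/2})$. We use
$$|q+pe^{i\vartheta}|^{N-n}\le e^{-2(1/t-1)\sigma^2\sin^2(\vartheta/2)}.$$

*If $t\le1/4$,* take $f=g$. Since $\mathbb E_p|g_{S_n}|\le C$, the discarded part is $O(e^{-5k^2})$.

*If $t>1/4$,* take $f=u$. Replacing $g$ by $u$ costs $e^{-k^2+O(k)}$. For indices with $|\xi_i-\xi|\le3k$ this follows from (16). For the others, unimodality of the binomial law gives $\mathbb P_p(S_{N-n}=j-i)\le C/\sigma$. Hence $\mathbb P(S_n=i|S_N=j)\le CW(i|\xi)$, and (5) and Lemma 4(b) apply. We also have
$$|\mathbb E_p[u_{S_n}e^{i\vartheta S_n}]|\le Ce^{-0.9\sigma^2\sin^2(\vartheta/2)}+Ce^{-c\sigma^2}. \tag{27}$$
To prove (27), first replace $u_j$ by $\mathsf s(j)\mathsf s(n-j)u_j$. By (7), in the untranslated coordinate, the expectation becomes
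$$b_n\int\Big(\sqrt p\,e^{i\vartheta/2}\sin\frac{x}{2\sqrt n}+\sqrt q\cos\frac x{2\sqrt n}\Big)^{2n}d\nu(x).$$
The squared modulus of the bracket is a quadratic form with trace $1$ and determinant $pq\sin^2(\vartheta/2)$. Let $\lambda_-$ be its smaller eigenvalue, which is at least the determinant. By Lemma 4(a), the integral is at most $C(1-\lambda_-)^n$ if $\lambda_-\le\frac14$, and at most $C\sqrt n(1-\lambda_-)^n$ otherwise. Both are at most $Ce^{-n\lambda_-}$. Now remove the factors $\mathsf s$ using (4), as in Lemma 5. Tilts of size at most $0.05$ change $pq$ by less than ten percent, and larger ones contribute $O(e^{-c\sigma^2})$. This proves (27). The discarded part is thus $O(e^{-0.8k^2-1.8(1/t-1)k^2})$, which suffices.

On the remaining range, the integrand of (26) equals $Wf(z)e^{\mathcal D_\xi(z-\xi)/t}$, where $p(z)=pe^{i\vartheta}/(q+pe^{i\vartheta})$. Here $z=\xi+i\sigma\vartheta+O(1/k)$. Deform this arc to a vertical segment, and replace $Wf$ by $v$ using (6) or (17). Up to an error $o(e^{-k^2+tk^2/2})$, we obtain
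$$\frac1{\sqrt{2\pi t}}\int_{-1.9k}^{1.9k}v(\xi+iy)\,e^{\mathcal D_\xi(iy)/t}(1+o(1))\,dy.$$
Insert $v=2H-H\Theta-H\Theta^{-1}$, together with (2) and (23). The three terms are Gaussian integrals centred at $y=0$, $-tk$ and $tk$. The first is $(2+o(1))H(0)$. The second is
$$-(1+o(1))H(0)e^{tk^2/2+bt}e^{i(k\xi-at^2+\Lambda t)},$$
and the third is its conjugate. This proves (25), hence (24) and Proposition 6(d). ∎

## 5. The ends of the interval

We must exclude very fast decay of $w$ starting at an endpoint. Take a sequence with $L\to\infty$, translated so that $J=[0,L]$. Pass to a subsequence along which $\mu$ and $\mu^0$ converge vaguely, $w$ converges locally uniformly in $\mathbb C$, and the distance from $0$ to the left wall tends to some $d_0\in[0,\infty]$.

In this section the symbols denote the limits. By (5) and Lemma 4, relation (6) and Lemmas 4 and 5 pass to the limit, with $J=[0,\infty)$. There are two cases.

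- **Poisson end ($d_0<\infty$).** In the variable $\lambda=(x+d_0)^2/4$, we have $W(j|\lambda)=e^{-\lambda}\lambda^j/j!$, $Q_j=\mathsf m(j)/j!$ and $R=-\int_1^\infty e^{-s\lambda}s^{-2}ds$.
- **Gaussian end ($d_0=\infty$).** Here $W$ is convolution with the standard normal density, $\mu^0=dx$, $u=W\nu$, $w=Wu$ and $R=0$.

We use the interpolation inequality $\|f\|_\infty\le C_r\|f\|_1^{r/(r+1)}\|f\|_{C^r}^{1/(r+1)}$ on unit intervals. Every derivative of $v$ is bounded near $+\infty$. So decay of the local integrals of $v$ implies pointwise decay, with an arbitrarily small loss in the exponent.

**Lemma 7.** $\limsup_{x\to\infty}x^{-2}\log|w(x)|=0$.

*Proof.* Otherwise $w$, and by Lemma 5 also $Wu$, is $O(e^{-cx^2})$. On $J$,
$$cW(u^2)\le W(u-g)=Wu+R-v\le Wu.$$

*Poisson end.* It follows that $\varrho=\limsup|u_j|^{1/j}<1$. The Laplace transform $\int e^{-s\lambda}d\nu$ has Taylor series $\sum Q_ju_j(1-s)^j$. For $\varrho<r<1$, it is therefore bounded on the $1/r$-neighbourhood of $[1,\infty)$. Cauchy's estimates give $|\int\lambda^ie^{-s\lambda}d\nu|\le C\,i!\,r^i$ for $s\ge1$. By (6),
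$$\int\lambda^iv\,d\mu^0=-\int\lambda^i(Wg+R)\,d\nu\le C\sum_j\frac{(i+j)!}{j!}r^{i+2j}\le C\,i!\Big(\frac r{1-r^2}\Big)^i.$$
Since $v\ge0$ on $J$, we get $v=O(e^{-a\lambda})$ for every $a<(1-\varrho^2)/\varrho$.

If $\varrho=0$, then $v$ has exponential type in the right half-plane and decays faster than every exponential on the positive axis. So $v\equiv0$ by Phragmén–Lindelöf. This is impossible, because $Wg$ is entire and $R$ is not.

If $\varrho>0$, then $Wg=v-R=O(e^{-a\lambda})$ for some $a\in(1-\varrho^2,1)$. By Phragmén–Lindelöf, $|Wg(\lambda)|\le Ce^{-a\operatorname{Re}\lambda+C|\operatorname{Im}\lambda|}$ for $\operatorname{Re}\lambda\ge0$. The identity
$$\sum_jQ_ju_jg_jt^j=\int e^{(t-1)\lambda}(Wg)(t\lambda)\,d\nu(\lambda)\qquad(0<t<1)$$
then continues the series analytically along $(0,1/(1-a))$. This interval contains the radius of convergence $\varrho^{-2}$. The coefficients are nonnegative, so this contradicts Pringsheim's theorem.

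*Gaussian end.* Put $Z(a)=\int e^{a\xi}u(\xi)g(\xi)\,d\xi$ for $a\ge1$. Then $B=\limsup_{a\to\infty}a^{-2}\log(1+Z(a))$ is finite. By (6), Cauchy–Schwarz and Lemma 4(b),
$$\int e^{ax}v\,dx=-\int e^{a\xi+a^2/2}g(\xi)u(\xi+a)\,d\xi\le C(1+Z(a)).$$
So $v(x)=O(e^{-x^2/4B'})$ as $x\to\infty$, for every $B'>B$. Consequently
$$Z(a)=e^{-a^2/2}\int e^{a(x+a)}v(x+a)\,d\nu(x)\le e^{(B-1/2+o(1))a^2}.$$
This forces $B=0$ and $Z(a)\to0$. Hence the analytic function $u$ vanishes on $(0,\infty)$, and so everywhere. But $u\to-1$ at $-\infty$. ∎

**Proposition 8.** *There are a constant $C_0$ and arbitrarily large $x$ with $|w(x)|\ge e^{-C_0x^{2/3}}$.*

*Proof.* Let $\mathsf k(x)^2=\max\{1,-\log\sup_{x'\ge x}|w(x')|\}$. The function $\mathsf k$ is nondecreasing and tends to infinity. By Lemma 7, $\liminf\mathsf k(x)/x=0$. We prove that $\liminf\mathsf k(x)/x^\alpha<\infty$, first for $\alpha=1/2$ and then for $\alpha=1/3$. In each case suppose instead that $\mathsf k(x)/x^\alpha\to\infty$.

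There are $X\to\infty$ such that $k_1=\mathsf k(X)$ satisfies $\mathsf k(4X)\le4k_1$, with $k_1=o(X)$ in the first case and $k_1=O(\sqrt X)$ in the second. Indeed, start from points satisfying the bound already known. Divide $x$ by $4$ as long as this divides $\mathsf k$ by more than $4$. This preserves the bound. It also keeps $\mathsf k(x)/x=o(1)$, so the stopping points tend to infinity.

For $x_1\ge2X$, consider
$$\kappa(x)=8k_1\big((x-x_1)/X\big)^\alpha\quad\text{on the half-line where }\kappa\ge k_1/2.$$
For $\alpha=1/2$ this is of type A, with $h=64k_1^2/X$. For $\alpha=1/3$ it is of type B with $\Lambda\to\infty$. In that case we increase the factor $8$ slightly so that $\Lambda\in2\pi\mathbb Z$.

Let $\Pi(x_1)$ be the supremum of $\omega_h/V_*$ on the half-line. By (10), $\log V_*=-(1+o(1))\kappa^2$. By the two-constants theorem and Lemma 4(a), a bound $|w|\le e^{-r^2}$ on $[x-r,x+r]$ implies $\omega_h(x)\le e^{-r^2+Crh}$ when $r\ge2h$. Thus $\omega_h\le e^{-(1-o(1))k_1^2}$ on the half-line. Likewise $\omega_h/V_*\to0$ as $x\to\infty$, uniformly in $x_1$.

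So the supremum is attained, $\Pi$ is continuous, and $\Pi(x_1)\to0$ as $x_1\to\infty$. On the other hand $\Pi(2X)>1$, since $|w(x)|\ge e^{-16k_1^2}$ for some $x\ge4X$. Choose $x_1$ with $\Pi(x_1)=1$, attained at $x_0$. Then $k=\kappa(x_0)\ge0.9k_1$, so $[x_0-\ell,x_0+\ell]$ lies in the half-line.

For each $X$, take a sufficiently late term of the original sequence, with base point $x_0$. These problems satisfy (T) with $\varepsilon=0$. This contradicts Proposition 6(a) when $\alpha=1/2$, and Proposition 6(c) when $\alpha=1/3$. ∎

We also note that, along the subsequence, every fixed interval $[0,X]$ contains a bounded number of atoms. At a Gaussian end, apply Hurwitz's theorem to $v$, whose limit tends to $-\infty$ at $-\infty$. At a Poisson end, apply Hurwitz's and Rolle's theorems to $\lambda\,\partial_\lambda^2v$, whose limit is entire and equals $-1$ at $\lambda=0$.

## 6. Proof of the main results

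It suffices to prove Theorem 1 along a subsequence of any sequence with $L\to\infty$. Take $J=[0,L]$, and choose the subsequence so that Section 5 applies at both ends. Define $k(x)\ge1$ and $\mathcal K(x)$ by
$$k(x)^2-k(x)=\log^+\frac1{\omega_1(x)},\qquad\mathcal K(x)=k(x)^3.$$
These are finite and continuous, since $w\equiv0$ would give $v=R<0$.

Suppose that $k=k(x_0)\to\infty$, $k^3=O(L)$, $[x_0-k^2,x_0+k^2]\subset J$, and
$$\mathcal K(x_0+x)\ge k^3+\tfrac32\Lambda x-\varepsilon x^2/k-Ck\qquad(|x|\le k^2), \tag{28}$$
with $\Lambda$ and $\varepsilon$ bounded. Then (10) shows that (T) holds in type B, with $C\varepsilon$ in place of $\varepsilon$. The condition $k^4/n\to0$ follows from $L\le\pi\sqrt n$.

**Lemma 9.** *Fix a positive multiple $\beta$ of $3\pi$. Given $x_*\in J$, let $x_0$ minimize $\mathcal K(x)+\beta|x-x_*|$ over $J$. Let $\Phi$ be the minimum and $k=k(x_0)$. Suppose that $\operatorname{dist}(x_*,\partial J)-\Phi/\beta\to\infty$.*

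*Then $|x_0-x_*|=O(k)$, and $[x_*,x_*+k]$ contains $(1+o(1))k^2/2\pi$ atoms. All but $o(k^2)$ of them have $\mu$-mass and gap $(1+o(1))2\pi/k$.*

*Proof.* We have $\operatorname{dist}(x_0,\partial J)-k^3/\beta\to\infty$, and $k\to\infty$ by Lemma 4(c). Suppose $M=|x_0-x_*|/k\to\infty$ along a subsequence. Minimality gives, for one choice of sign,
$$\mathcal K(x_0+x)\ge k^3\pm\beta x-2\beta(|x|-Mk)_+\ge k^3\pm\beta x-\frac{\beta x^2}{2Mk}.$$
This is (28) with $\Lambda\in2\pi\mathbb Z$ and $\varepsilon\to0$, contrary to Proposition 6(c). So $M$ is bounded.

Minimality also gives $\mathcal K(x_0+x)\ge k^3-\beta|x|$. This implies (28) with $\Lambda=0$ and $\varepsilon=\beta$. Now apply Proposition 6(b). ∎

Since Lemma 9 holds for every sequence, its conclusions hold uniformly once $\operatorname{dist}(x_*,\partial J)-\Phi/\beta$ is large.

**The edges.** By Proposition 8, there are a constant $C_1$ and arbitrarily large fixed $X$ such that $\mathcal K(X)\le C_1X$ for all late terms. Fix a multiple $\beta\ge2C_1$ of $3\pi$, and then such an $X$ large enough. For $X\le x_*\le L/2$,
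$$\Phi\le\mathcal K(X)+\beta(x_*-X)\le\beta(x_*-X/2).$$
So Lemma 9 applies, with $k^3\le\beta x_*$. Cover $[X,\delta L]$ by consecutive intervals $[x_*,x_*+k]$, each containing at most $k^2$ atoms. With the last remark of Section 5, this gives
$$\#\{\text{atoms in }[0,\delta L]\}\le C(\delta L)^{4/3}+O(1). \tag{29}$$
The same holds at the right end.

**The profile.** Pass to a further subsequence along which $\mathcal K(Lt)/L$ epi-converges (Γ-converges) on $[0,1]$ to a lower semicontinuous function $f\ge0$. Minima of continuous perturbations then converge. The points $x_0$ just constructed show that $f(t)\le C\min(t,1-t)$.

Let $\chi\in C^2$, and suppose that $f-\chi$ has a local minimum at $t_0\in(0,1)$. We may assume the minimum is strict. Then $\mathcal K(x)-L\chi(x/L)$ has minimizers $x_0$, over a neighbourhood of size comparable to $L$, with $x_0/L\to t_0$ and $\mathcal K(x_0)=O(L)$. At these points (28) holds with $\frac32\Lambda=\chi'(x_0/L)$ and $\varepsilon=O(k/L)\to0$. Also $k\to\infty$ and $k^3=O(d)$. Proposition 6(d) gives
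$$|\chi'(t_0)|=3\pi/2.$$

In particular, for $\lambda\ne\pm3\pi/2$, the function $f(t)-\lambda t$ attains its minimum over every compact interval at an endpoint. By continuity in $\lambda$ this holds for all $\lambda$, so $f$ is concave. A concave function is twice differentiable almost everywhere, and at such points a parabola touches it from below. Hence $|f'|=3\pi/2$ almost everywhere. Since $f(0+)=f(1-)=0$,
$$f(t)=\tfrac{3\pi}2\min(t,1-t).$$

**The count.** Apply Lemma 9 with $\beta=3\pi$ and $x_*\in[\delta L,(1-\delta)L]$. Since $f$ is $\frac{3\pi}2$-Lipschitz, $\Phi=Lf(x_*/L)+o(L)$. So the hypothesis of the lemma holds, and $k=(1+o(1))k_*(x_*)$ uniformly. Sum over consecutive intervals, use (29), and let $\delta\to0$. This gives
$$K=(1+o(1))\int_J\frac{k_*(x)}{2\pi}\,dx=(c_*+o(1))L^{4/3}.$$
The statements about gaps and probabilities follow from Lemma 9 and (8). This proves Theorem 1. ∎

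**Proof of Corollary 2.** Part 1 is the case $L=\pi\sqrt n$.

For part 2, fix $A$ and $\lambda_0$, restrict $p$ to $[\lambda_0/n,(\lambda_0+A)/n]$, and let $n\to\infty$. The Fisher length tends to $L=2(\sqrt{A+\lambda_0}-\sqrt{\lambda_0})$. For part 3, take $J$ of length $L=2A$ centred at $p=1/2$.

As in Section 5, any weak limit of the optimal binomial inputs satisfies the optimality conditions of the limiting channel. It is therefore the optimal input of that channel. That input is unique, because the optimal output is unique and determines the input.

The number of atoms cannot increase under a weak limit, which gives the upper bound. For the lower bound, fix $\delta>0$ and take $L$ large. By Theorem 1, at least $(c_*-\delta)L^{4/3}$ atoms have probability at least $cL^{-4/3}$ and mutual distances at least $cL^{-1/3}$. These bounds do not depend on $n$, so these atoms remain distinct atoms in the limit. ∎

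Finally, (8) says that $\mathrm{Cap}=\log(L/\sqrt{2\pi e})+o(1)$. For all three channels, the law observed in [2] therefore takes the exact form
$$K\sim c_*(2\pi e)^{2/3}\,e^{4\,\mathrm{Cap}/3}=1.053\ldots\,e^{4\,\mathrm{Cap}/3}.$$
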